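\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Bir}{{\rm Bir}}
\newcommand{\Cr}{{\rm Cr}}
\newcommand{\BS}{{\rm BS}}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\per}{{\rm per}}

\begin{document}

\title[Birational actions]{Birational actions\\ of Baumslag--Solitar groups\\ and Higman groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Baumslag--Solitar groups embed into the group $\Bir(X)$ of birational self-maps of an algebraic variety $X$ of arbitrary dimension in characteristic zero: they are exactly the residually finite ones. This was known for the plane. More precisely, in every characteristic, each homomorphism $\BS(m,n)\to\Bir(X)$ factors through the largest residually finite quotient of $\BS(m,n)$. In particular, no Cremona group contains $\BS(2,3)$. We also prove that a generalized Baumslag--Solitar group contained in $\Bir(X)$ is linear, that every homomorphism from Higman's group to $\Bir(X)$ is trivial, and that every image of the Baumslag--Gersten group in $\Bir(X)$ is cyclic. The proofs rest on the fact that a birational map with two conjugate powers of different absolute exponents is periodic at almost all points over a large finite field.
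\end{abstract}

\maketitle

\section{Introduction}

Much is known about the finitely generated subgroups of the plane Cremona group. In higher dimensions, where the classification of birational maps by the growth of their degrees is not at hand, it can be difficult to decide whether even a group with two generators and one relation acts faithfully.

We fix an algebraically closed field $k$, whose characteristic is arbitrary unless stated otherwise. The letter $X$ denotes an irreducible algebraic variety over $k$, and $\Bir(X)$ its group of birational self-maps. The Cremona group of rank $d$ is $\Cr_d=\Bir(\mathbb P^d)$.

By the theorem of Bass and Lubotzky \cite{BL83}, finitely generated groups of \emph{biregular} automorphisms of $X$ are residually finite. S.~Cantat asked whether this remains true for $\Bir(X)$ (see \cite{Co13}). The classical groups against which such a statement is tested are the Baumslag--Solitar groups \cite{BS62}
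\[
\BS(m,n)=\langle a,t\mid ta^mt^{-1}=a^n\rangle,\qquad m,n\in\mathbb Z\setminus\{0\},
\]
and Higman's group \cite{Hi51}
\[
H=\langle a_i,\ i\in\mathbb Z/4\mid a_{i+1}a_ia_{i+1}^{-1}=a_i^2\rangle,
\]
which is infinite and has no nontrivial finite quotients. We consider the following questions.

\vskip 1.5mm

(Q1) For which $m$ and $n$ does $\BS(m,n)$ embed into $\Bir(X)$ for some $X$?

\vskip 1mm

(Q2) Which elements of $\BS(m,n)$ act trivially in all birational actions?

\vskip 1mm

(Q3) Does $H$ admit a nontrivial birational action on some $X$?

\vskip 1.5mm

For the complex plane, question (Q1) was answered by Blanc and D\'eserti \cite{BD15}: if $|m|$, $|n|$, and $1$ are distinct, then $\Cr_2$ does not contain $\BS(m,n)$. Their proof, like the study of distortion in \cite{CC20}, uses the description of degree growth on surfaces. To our knowledge, none of (Q1)--(Q3) has been answered for $\Cr_d$ with any $d\geqslant 3$. The known constructions of finitely generated groups that lie in no Cremona group use an unsolvable word problem \cite{Co13}, Kazhdan's property (T) and its variants \cite{CX18}, or large finite subgroups (the Jordan property, \cite{PS16}, \cite{Bi21}). The groups $\BS(m,n)$ and $H$, in contrast, have solvable word problem, act on trees without fixed points, and are torsion-free.

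Our first result answers (Q1).

\begin{theorem}\label{main1}
If ${\rm char}(k)=0$, then the following conditions on nonzero integers $m$, $n$ are equivalent:
\begin{enumerate}[\rm(a)]
\item $\BS(m,n)$ embeds into $\Bir(X)$ for some $X$;
\item $|m|=1$, or $|n|=1$, or $|m|=|n|$;
\item $\BS(m,n)$ embeds into $\Cr_2$.
\end{enumerate}
The implication {\rm(a)$\Rightarrow$(b)} holds in every characteristic.
\end{theorem}

By \cite{Me72}, condition (b) means that $\BS(m,n)$ is residually finite.

Theorem \ref{main1} is deduced from the answer to (Q2). Put $\delta=\gcd(m,n)>0$, and let $R(m,n)$ be the normal closure in $\BS(m,n)$ of the commutators
\begin{equation}\label{comm}
[\,t^jat^{-j},\,a^\delta\,],\qquad j\in\mathbb Z.
\end{equation}
Moldavanskii \cite{Mo10} proved that $R(m,n)$ is the intersection of all subgroups of finite index in $\BS(m,n)$.

\begin{theorem}\label{main2}\
\begin{enumerate}[\rm(a)]
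\item The kernel of every homomorphism $\BS(m,n)\to\Bir(X)$ contains $R(m,n)$.
\item If ${\rm char}(k)=0$, then $R(m,n)$ is the kernel of a homomorphism $\BS(m,n)\to\Cr_2$.
\end{enumerate}
\end{theorem}

For instance, if $m$ and $n$ are coprime, then every image of $\BS(m,n)$ in $\Bir(X)$ is metabelian. Statement (b) is elementary. Statement (a) comes from the following property of centralizers, in which $v_p$ is the $p$-adic valuation.

\begin{theorem}\label{centr}
Let $a,t\in\Bir(X)$ satisfy $ta^mt^{-1}=a^n$, where $mn\neq0$. Let $p$ be a prime with $v_p(m)\neq v_p(n)$, and let $N$ be a positive integer with
$v_p(N)\geqslant\min\{v_p(m),v_p(n)\}$.
Then $a^N$ and $a^{pN}$ have the same centralizer in $\Bir(X)$.
\end{theorem}

Theorem \ref{centr} also applies to arbitrary groups with a commensurated cyclic subgroup.

\begin{theorem}\label{commens}
Let $G$ be a finitely generated subgroup of $\Bir(X)$, and let $a\in G$ be an element of infinite order such that $g\langle a\rangle g^{-1}\cap\langle a\rangle$ is nontrivial for every $g\in G$. Then, for some $M\geqslant1$, the normal closure of $a^M$ in $G$ is Abelian.
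\end{theorem}

Recall that a \emph{generalized Baumslag--Solitar group} is a finitely generated group acting without inversions on a tree, with infinite cyclic vertex and edge stabilizers.

\begin{corollary}\label{gbs}
A generalized Baumslag--Solitar group that embeds into $\Bir(X)$ for some $X$ is linear over $\mathbb Q$.
\end{corollary}

In characteristic zero the converse is clear, since ${\rm GL}_d(\mathbb Q)\subset\Cr_d$.

Our last main result answers (Q3).

\begin{theorem}\label{main3}
Let $r\geqslant1$, and for every $i\in\mathbb Z/r$, let $m_i$, $n_i$ be nonzero integers with $|m_i-n_i|=1$. Let $a_i,t_i\in\Bir(X)$ be such that $t_i$ is conjugate to $a_{i+1}$ and
\[
t_i\,a_i^{m_i}\,t_i^{-1}=a_i^{n_i}\quad\mbox{for every $i\in\mathbb Z/r$}.
\]
Then every $a_i$ is the identity map.
\end{theorem}

\begin{corollary}\label{hig}\
\begin{enumerate}[\rm(a)]
\item Every homomorphism from Higman's group $H$ to $\Bir(X)$ is trivial.
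\item More generally, for nonzero integers $m_i$, $n_i$, the group
\[
\langle a_i,\ i\in\mathbb Z/r\mid a_{i+1}a_i^{m_i}a_{i+1}^{-1}=a_i^{n_i}\rangle
\]
has a nontrivial homomorphism to $\Bir(X)$ for some $X$ if and only if $|m_i-n_i|\neq1$ for some $i$.
\item Every image in $\Bir(X)$ of the Baumslag--Gersten group
\[
\langle a,b\mid (bab^{-1})\,a\,(bab^{-1})^{-1}=a^2\rangle
\]
is cyclic.
\end{enumerate}
\end{corollary}

The counterparts of (a) and (c) for finite quotients are the theorems of Higman \cite{Hi51} and Baumslag \cite{Ba69}.

The proofs begin with reduction to a finite field and counting points, as in Cornulier's proof that the Cremona groups are sofic \cite{Co13}. We place the set of $\mathbb F_q$-points inside an infinite set on which the group acts exactly; enlargements of this kind are used, for hypersurfaces, in \cite{CC19}. The set of points has size polynomial in $q$, and a word of length $l$ moves only a proportion $O(l/q)$ of it outside. If $ta^mt^{-1}=a^n$ with $|m|\neq|n|$, then $a^N$ has length $O(\log N)$. The main observation is that this forces almost all points to have \emph{finite} $\langle a\rangle$-orbits. The sizes of these orbits then play the role that the order of $a$ plays in a finite quotient. For Theorem \ref{main3}, we use an averaged form of Higman's argument with the least prime divisor.

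Sections \ref{models} and \ref{periods} contain these constructions. Theorem \ref{centr} is proved in Section \ref{p1}, Theorems \ref{main1} and \ref{main2} in Section \ref{p2}, Theorem \ref{commens} and Corollary \ref{gbs} in Section \ref{p3}, and Theorem \ref{main3} and Corollary \ref{hig} in Section \ref{p4}.

\section{Conventions and notation}

We assume that $d:=\dim X\geqslant1$, since otherwise $\Bir(X)$ is trivial.

The identity of a group is $e$, and $[g,h]=ghg^{-1}h^{-1}$.

Every finitely generated group is equipped with a finite symmetric generating set $S$, and $|g|$ is the word length of $g$ with respect to $S$.

$|A|$ is the cardinality of a set $A$.

If a group acts on a set $Y$, then $\per_g(y)\in\{1,2,\ldots,\infty\}$ is the cardinality of the $\langle g\rangle$-orbit of $y\in Y$.

$\Aff(\mathbb Q)$ is the group of maps $z\mapsto\alpha z+\beta$ with $\alpha\in\mathbb Q^*$, $\beta\in\mathbb Q$.

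$\log$ is the natural logarithm.

\section{Almost invariant sets of polynomial size}\label{models}

\begin{lemma}\label{special}
Let $G$ be a finitely generated subgroup of $\Bir(X)$, and let $E$ be a finite subset of $G\setminus\{e\}$. There are a finite field $F$, a geometrically integral affine variety $X_0$ of dimension $d$ over $F$, and a homomorphism from $G$ to the group of birational self-maps of $X_0$ over $F$, whose kernel does not meet $E$.
\end{lemma}

This is a standard specialization argument (cf.\ \cite{Co13}); we include it for completeness.

\begin{proof}
Replacing $X$ by an open subset, we assume that it is affine. By spreading out (see \cite[6.9.1, \S8, \S9]{EGA}), there are a finitely generated subring $B\subset k$ and a flat affine $B$-scheme $\mathcal X$ of finite type, with geometrically integral fibers of dimension $d$, such that $\mathcal X\times_Bk=X$. The scheme $\mathcal X$ is integral.

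Call a $B$-isomorphism between two open subschemes of $\mathcal X$ \emph{admissible} if these subschemes meet every fiber. After enlarging and localizing $B$, we may assume that each $s\in S$ is induced by an admissible isomorphism. Since the fibers are irreducible, the composite of two admissible isomorphisms, taken where it is defined, is admissible. Hence every $g\in G$ is induced by an admissible isomorphism $g_B\colon\mathcal U_g\to\mathcal V_g$.

Two admissible isomorphisms inducing the same $g$ agree on the generic fiber of the intersection of their domains. As $\mathcal X$ is integral and separated, they agree on the whole intersection. Therefore restriction to any fiber defines a homomorphism from $G$ to the group of birational self-maps of this fiber.

For $g\in E$, the complement in $\mathcal U_g$ of the equalizer of $g_B$ and the inclusion $\mathcal U_g\hookrightarrow\mathcal X$ is open and nonempty. By flatness, so is its image in ${\rm Spec}\,B$. Choose a closed point of ${\rm Spec}\,B$ lying in these images for all $g\in E$. Its residue field $F$ is finite, and the fiber $X_0$ over it has the required properties.
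\end{proof}

\begin{proposition}\label{model}
Let $G$ and $E$ be as in Lemma {\rm\ref{special}}. There are a constant $C$, an infinite set $Q$ of integers $\geqslant2$, and, for every $q\in Q$, a $G$-set $Y_q$ with a nonempty finite subset $A_q$ such that
\begin{enumerate}[\rm(a)]
\item $|A_q|\leqslant Cq^d$;
\item $|gA_q\setminus A_q|\leqslant C\,|g|\,|A_q|/q$ for every $g\in G$;
\item every $g\in E$ fixes at most $C|A_q|/q$ points of $A_q$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $F$ and $X_0$ from Lemma \ref{special}, and put $K=F(X_0)$. Each $g\in G$ defines an $F$-automorphism $g^*$ of $K$, and $(gh)^*=h^*g^*$. For a finite extension $\mathbb F_q$ of $F$, let $Y_q$ be the set of all pairs $(\mathcal O,\varphi)$, where $\mathcal O$ is an $F$-subalgebra of $K$ and $\varphi\colon\mathcal O\to\mathbb F_q$ is a homomorphism of $F$-algebras. The group $G$ acts on $Y_q$ by
\[
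g\cdot(\mathcal O,\varphi)=\big((g^*)^{-1}(\mathcal O),\,\varphi\circ g^*\big).
\]

To a point $x\in X_0(\mathbb F_q)$ assign the pair formed by its local ring and the evaluation at $x$. This assignment is injective, because the local ring contains the coordinate ring of $X_0$. We identify $X_0(\mathbb F_q)$ with its image in $Y_q$ and denote it by $A_q$.

For $g\in G$, choose a nonempty open subset $U_g\subseteq X_0$ that is mapped by $g$ isomorphically onto an open subset of $X_0$. By construction,
\begin{equation}\label{agree}
g\cdot x=g(x)\in A_q\quad\mbox{for all $x\in U_g(\mathbb F_q)$}.
\end{equation}

By the Lang--Weil estimates \cite{LW54}, $|A_q|=q^d+O(q^{d-1/2})$, while a fixed proper closed subset of $X_0$ has $O(q^{d-1})$ points over $\mathbb F_q$. Let $Q$ consist of all sufficiently large powers of $|F|$. Then (a) holds. For $g\in S$, inequality (b) follows from \eqref{agree}. It extends to all $g\in G$ because
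\[
ghA_q\setminus A_q\subseteq g(hA_q\setminus A_q)\cup(gA_q\setminus A_q).
\]
Finally, let $g\in E$. By \eqref{agree}, a point of $A_q$ fixed by $g$ lies either outside $U_g$ or in the fixed locus of $g|_{U_g}$. The union of these two sets is a proper closed subset of $X_0$. This gives (c).
\end{proof}

Whenever $G$ and $E$ have been chosen, we fix the data of Proposition \ref{model} and write $Y=Y_q$, $A=A_q$. The symbol $O(\cdot)$ refers to $q\to\infty$ in $Q$. Its constant may depend on $G$, $E$, and the fixed elements and relations under discussion, but not on $q$.

For a function $f\colon Y\to\mathbb R$ and a subset $Z\subseteq Y$, put
\[
\mu(f)=\frac1{|A|}\sum_{y\in A}f(y),\qquad \mu(Z)=\frac{|Z\cap A|}{|A|}.
\]
Since $|gA\setminus A|=|A\setminus gA|$, Proposition \ref{model}(b) gives, for every $g\in G$,
\begin{equation}\label{inv}
|\mu(f\circ g)-\mu(f)|\leqslant \frac{2C|g|}{q}\sup|f|,\qquad
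|\mu(gZ)-\mu(Z)|\leqslant\frac{C|g|}{q}.
\end{equation}

\section{Periods of distorted elements}\label{periods}

In this section, $G$ and $E$ are as above, and $a,t\in G$ satisfy
\begin{equation}\label{rel}
ta^mt^{-1}=a^n,\qquad mn\neq0,\quad |m|\neq|n|.
\end{equation}
Replacing $t$ by $t^{-1}$ interchanges $m$ and $n$. We start with a well-known fact.

\begin{lemma}\label{dist}
There is a constant $c$ such that $|a^N|\leqslant c\log(|N|+2)$ for all $N\in\mathbb Z$.
\end{lemma}

\begin{proof}
We may assume that $|m|<|n|$. Write $N=nu+v$ with $|v|<|n|$ and $|nu|\leqslant|N|$. Then $a^N=ta^{mu}t^{-1}a^v$, so that
\[
|a^N|\leqslant|a^{mu}|+2|t|+|n|\,|a|,\qquad |mu|\leqslant |m/n|\,|N|.
\]
After $O(\log(|N|+2))$ such steps the exponent becomes zero.
\end{proof}

\begin{lemma}\label{finite}
The set $L=\{y\in Y\mid\per_a(y)>2|A|\}$ satisfies
\[
\mu(L)=O\Big(\frac{\log q}{q}\Big).
\]
\end{lemma}

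\begin{proof}
Count the pairs $(y,i)$ with $y\in A$, $1\leqslant i\leqslant2|A|$, and $a^iy\notin A$.

If $y\in L\cap A$, then the $2|A|$ points $a^iy$ are distinct, so at least $|A|$ of them lie outside $A$. Thus there are at least $\mu(L)|A|^2$ pairs.

On the other hand, Lemma \ref{dist} and Proposition \ref{model}(a) give $|a^i|=O(\log q)$ uniformly for $1\leqslant i\leqslant 2|A|$. By Proposition \ref{model}(b), each $i$ occurs in $O(|A|\log q/q)$ pairs. Thus there are $O(|A|^2\log q/q)$ pairs.
\end{proof}

\begin{proposition}\label{val}
Let $p$ be a prime with $v_p(m)\neq v_p(n)$, and let
\[
Z_p=\big\{y\in Y\mid \per_a(y)<\infty,\ \ v_p(\per_a(y))\leqslant\min\{v_p(m),v_p(n)\}\big\}.
\]
Then $\mu(Y\setminus Z_p)=O(\log q/q)$.
\end{proposition}

\begin{proof}
We may assume that $\alpha:=v_p(m)$ is less than $\beta:=v_p(n)$. Let $W$ be the set of points $y$ with finite $\per_a(y)$ and $v_p(\per_a(y))>\alpha$. Since $Y\setminus Z_p\subseteq L\cup W$, it suffices, by Lemma \ref{finite}, to estimate $\mu(W)$.

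Let $y\in W$ and $P=\per_a(y)$. By \eqref{rel}, $\per_{a^n}(ty)=\per_{a^m}(y)$. Hence $P'=\per_a(ty)$ is finite, and
\[
P'/\gcd(P',n)=P/\gcd(P,m).
\]
Taking valuations, we get $\max\{v_p(P')-\beta,0\}=v_p(P)-\alpha>0$, that is,
\[
v_p(P')=v_p(P)+\beta-\alpha\geqslant v_p(P)+1.
\]
In particular, $ty\in W$. By induction, $p^j$ divides $\per_a(t^jy)$ for every $j\geqslant0$.

Let $j$ be the least integer with $2^j>2|A|$. Then $t^jW\subseteq L$ and $j=O(\log q)$. By \eqref{inv} and Lemma \ref{finite},
\[
\mu(W)\leqslant\mu(L)+Cj|t|/q=O(\log q/q).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{centr}}\label{p1}

Suppose that $g\in\Bir(X)$ commutes with $a^{pN}$ but not with $a^N$. Apply Proposition \ref{model} to
\[
G=\langle a,t,g\rangle,\qquad E=\{h\},\quad\mbox{where } h=g^{-1}a^{-N}ga^N\neq e.
\]
Since $v_p(m)\neq v_p(n)$, condition \eqref{rel} holds.

Let $y\in Z_p\cap g^{-1}Z_p$, and let $P$ be the least common multiple of $\per_a(y)$ and $\per_a(gy)$. Then $v_p(P)\leqslant v_p(N)$, so $\gcd(pN,P)$ divides $N$. Hence there is an integer $u$ with $upN\equiv N\pmod P$, and
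\[
ga^Ny=ga^{upN}y=a^{upN}gy=a^Ngy.
\]
Thus $h$ fixes every point of $Z_p\cap g^{-1}Z_p$. By Proposition \ref{val} and \eqref{inv},
\[
\mu(Z_p\cap g^{-1}Z_p)=1-O(\log q/q).
\]
For large $q$, this contradicts Proposition \ref{model}(c). \hfill$\square$

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{p2}

Write $m=\delta m'$, $n=\delta n'$, and put $b_j=t^jat^{-j}$ for $j\in\mathbb Z$.

\begin{proof}[Proof of Theorem {\rm\ref{main2}}]
(a) We denote the images of $a$, $t$, $b_j$ in $\Bir(X)$ by the same letters. By induction,
\[
t^ja^{\delta (m')^j}t^{-j}=a^{\delta (n')^j}\quad\mbox{for all $j\geqslant0$}.
\]
So $b_j$ commutes with $a^{\delta (n')^j}$, and $b_{-j}$ commutes with $a^{\delta (m')^j}$. Every prime $p$ dividing $m'n'$ satisfies
\[
v_p(m)\neq v_p(n),\qquad\min\{v_p(m),v_p(n)\}=v_p(\delta).
\]
Theorem \ref{centr} therefore allows us to remove the prime factors of $(n')^j$ and $(m')^j$ from these exponents one at a time. It follows that $b_j$ and $b_{-j}$ commute with $a^\delta$, so all elements \eqref{comm} lie in the kernel.

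(b) Put $\Gamma=\BS(m,n)/R(m,n)$. The subgroup $D$ of $\Gamma$ generated by all $b_j^\delta$ is Abelian and normal, and
\[
\Gamma/D=\langle a,t\mid a^\delta=e\rangle=(\mathbb Z/\delta)*\mathbb Z.
\]
Sending $a$ to $z\mapsto z+1$ and $t$ to $z\mapsto(n/m)z$ defines a homomorphism $\theta\colon\Gamma\to\Aff(\mathbb Q)$.

We claim that $\theta$ is injective on $D$. Consider the epimorphism of Abelian groups $\psi\colon\mathbb Z[x,x^{-1}]\to D$, $x^j\mapsto b_j^\delta$. Since $b_{j+1}^m=b_j^n$, it is trivial on the ideal $I$ generated by $m'x-n'$. The map $\theta(\psi(f))$ is the translation by $\delta f(n'/m')$. By Gauss's lemma, this number is zero only for $f\in I$. This proves the claim. Hence $\Gamma$ embeds into $\Aff(\mathbb Q)\times\big((\mathbb Z/\delta)*\mathbb Z\big)$.

Both factors embed into ${\rm PGL}_2(k)$. For the first, this is clear. For the second, let $\zeta\in\mathbb C$ be a primitive $\delta$th root of unity, let $\varepsilon>0$ be a small rational number, and put
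\[
\sigma(z)=\zeta z,\qquad\tau(z)=2+\frac{\varepsilon^2}{z-1}.
\]
Let $\Omega$ be the union of the closed discs of radius $\varepsilon$ centered at $1$ and $2$. The nonidentity powers of $\sigma$ map $\Omega$ into its complement, and all $\tau^j$ with $j\neq0$ map this complement into $\Omega$. By the ping-pong lemma, $\langle\sigma,\tau\rangle=(\mathbb Z/\delta)*\mathbb Z$. This group is defined over $\mathbb Q(\zeta)$, which embeds into $k$.

Thus $\Gamma$ acts faithfully on $\mathbb P^1\times\mathbb P^1$, and so embeds into $\Cr_2$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main1}}]
(a)$\Rightarrow$(b) Suppose that (b) fails. As $\BS(m,n)$ and $\BS(n,m)$ are isomorphic, we may assume that $2\leqslant|m|<|n|$. Then $m\nmid1$ and $n\nmid\delta$. By Britton's lemma \cite[Chap.\,IV, Sect.\,2]{LS77}, the element
\[
tat^{-1}a^\delta ta^{-1}t^{-1}a^{-\delta}\in R(m,n)
\]
is not the identity. By Theorem \ref{main2}(a), condition (a) fails. No assumption on ${\rm char}(k)$ was used here.

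(b)$\Rightarrow$(c) If $|m|=1$ or $|n|=1$, then, of any two elements $b_i$, $b_j$, one is a power of the other. If $|m|=|n|$, then $a^\delta=b_j^{\pm\delta}$ for every $j$. In both cases $R(m,n)$ is trivial, and Theorem \ref{main2}(b) applies.

(c)$\Rightarrow$(a) This is clear.
\end{proof}

\section{Proofs of Theorem \ref{commens} and Corollary \ref{gbs}}\label{p3}

\begin{proof}[Proof of Theorem {\rm\ref{commens}}]
For $g\in G$, choose nonzero integers $m$, $n$ with $ga^mg^{-1}=a^n$, and put $\Delta(g)=n/m$. Since $a$ has infinite order, this defines a homomorphism $\Delta\colon G\to\mathbb Q^*$. Let $\Pi$ be the set of primes $p$ for which $v_p\circ\Delta$ is nonzero. It is finite, because $G$ is finitely generated. For every $p\in\Pi$, fix a relation $t_pa^{m_p}t_p^{-1}=a^{n_p}$ in $G$ with $m_pn_p\neq0$ and $v_p(m_p)\neq v_p(n_p)$.

Choose $M\geqslant1$ divisible by all $m_p$ and such that, for every $s\in S$,
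\[
M\Delta(s)\in\mathbb Z\quad\mbox{and}\quad sa^Ms^{-1}=a^{M\Delta(s)}.
\]
Let $g=s_l\cdots s_1$ with $s_i\in S$. There is a positive integer $u$, all of whose prime factors lie in $\Pi$, such that $u\Delta(s_i\cdots s_1)\in\mathbb Z$ for all $i$. Conjugating successively by $s_1,\ldots,s_l$, we obtain
\[
ga^{Mu}g^{-1}=a^{Mu'},\quad\mbox{where }u'=u\Delta(g)\in\mathbb Z.
\]
Therefore $gag^{-1}$ commutes with $a^{M|u'|}$. All prime factors of $u'$ lie in $\Pi$, so repeated application of Theorem \ref{centr} shows that $gag^{-1}$ commutes with $a^M$. As $g$ is arbitrary, the conjugates of $a^M$ commute pairwise.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{gbs}}]
Let $G\subseteq\Bir(X)$ be a generalized Baumslag--Solitar group, $T$ the corresponding tree, and $a$ a generator of a vertex stabilizer. Any two vertex stabilizers are commensurable. By Theorem \ref{commens}, the normal closure $D$ of some $a^M\neq e$ is Abelian. It is generated by commuting elements each of which fixes a vertex, so every finitely generated subgroup of $D$ fixes a vertex.

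Suppose that $D$ fixes a vertex. Then $D$ is infinite cyclic, and $G/D$ acts with finite stabilizers on the subtree $T^D$. Being finitely generated, $G/D$ is virtually free (see \cite[Chap.\,II, 2.6]{Se80}). Hence a subgroup of finite index in $G$ is a central extension of a finitely generated free group by $D$, and is therefore their direct product. This subgroup is linear over $\mathbb Q$, and hence so is $G$.

Suppose that $D$ fixes no vertex. Write $D$ as an increasing union of finitely generated subgroups. Their fixed subtrees form a decreasing sequence with empty intersection, which determines an end of $T$ fixed by $D$. It is the only such end, since otherwise $D$ would fix a line pointwise. Therefore $G$ fixes this end.

Let $G_0$ be the normal subgroup of $G$ consisting of the elements that fix pointwise some ray going to this end. It contains $D$, and $G/G_0$ embeds into $\mathbb Z$. The group $G_0$ is an increasing union of torsion-free cyclic groups, so it is isomorphic to a nonzero subgroup of $\mathbb Q$. Its automorphisms are multiplications by rational numbers. Consequently $G$ embeds into $\Aff(\mathbb Q)\times\mathbb Z$, which is linear over $\mathbb Q$.
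\end{proof}

\section{Proofs of Theorem \ref{main3} and Corollary \ref{hig}}\label{p4}

Higman's argument compares the least primes dividing the orders of the generators in a finite quotient. In our situation the periods vary from point to point, so we compare averages instead. For an element $g$ of a group acting on a set $Y$, define $w_g\colon Y\to[0,2]$ by
\[
w_g(y)=\begin{cases}
0&\mbox{if $\per_g(y)=1$},\\
1/\log\ell&\mbox{if $1<\per_g(y)<\infty$ and $\ell$ is its least prime divisor},\\
1/\log2&\mbox{if $\per_g(y)=\infty$}.
\end{cases}
\]
Clearly,
\begin{equation}\label{conj}
w_{hgh^{-1}}\circ h=w_g.
\end{equation}

\begin{lemma}\label{orbit}
Let $a$, $t$ be permutations of a set $Y$ such that $ta^mt^{-1}=a^n$, where $mn\neq0$ and $|m-n|=1$. Let $\Omega$ be a finite $\langle a\rangle$-orbit whose cardinality $P$ is greater than $1$ and coprime to $mn$. Then
\[
\frac1P\sum_{y\in\Omega}\big(w_t(y)-w_a(y)\big)\geqslant\frac1{30\,(\log P)^2}.
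\]
\end{lemma}

\begin{proof}
Let $\ell$ be the least prime divisor of $P$. As $mn$ is even, $\ell\geqslant3$. As $|m-n|=1$, the order of $n/m$ in $\mathbb F_\ell^*$ is greater than $1$. Let $\ell'$ be a prime divisor of this order. It divides $\ell-1$, so $\ell'=2$ if $\ell=3$, and $\ell'\leqslant(\ell-1)/2$ if $\ell\geqslant5$. In both cases,
\begin{equation}\label{smaller}
\ell'\leqslant2\ell/3.
\end{equation}

Let $\Omega_0$ be the set of $y\in\Omega$ such that $\per_t(y)$ is finite and not divisible by $\ell'$. We claim that $|\Omega_0|\leqslant P/\ell$.

Indeed, let $y,y'\in\Omega_0$ and $N=\per_t(y)\,\per_t(y')$. Then $t^N$ fixes $y$ and $y'$. Since $\ell'\nmid N$, we have $\ell\nmid n^N-m^N$. Since $m$ is invertible modulo $P$, we can write $y'=a^{um^N}y$ with $u\in\mathbb Z$. From $t^Na^{m^N}t^{-N}=a^{n^N}$ we get
\[
a^{um^N}y=y'=t^Ny'=a^{un^N}t^Ny=a^{un^N}y.
\]
So $P$ divides $u(n^N-m^N)$, whence $\ell$ divides $u$. Thus $\Omega_0$ lies in a single $\langle a^\ell\rangle$-orbit, which proves the claim.

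We have $w_a=1/\log\ell$ on $\Omega$, and $w_t\geqslant1/\log\ell'$ on $\Omega\setminus\Omega_0$. By the claim and \eqref{smaller}, the average in the statement is at least
\[
\frac{1-1/\ell}{\log(2\ell/3)}-\frac1{\log\ell}
=\frac{\log(3/2)-(\log\ell)/\ell}{\log\ell\cdot\log(2\ell/3)}.
\]
The numerator is at least $\log(3/2)-(\log3)/3>1/30$. The denominator is positive and at most $(\log P)^2$.
\end{proof}

\begin{lemma}\label{gain}
In the setting of Section {\rm\ref{models}}, let $a\in E$ and $t\in G$ satisfy $ta^mt^{-1}=a^n$, where $mn\neq0$ and $|m-n|=1$. Then there is $c>0$ such that, for all sufficiently large $q\in Q$,
\[
\mu(w_t)-\mu(w_a)\geqslant c/(\log q)^2.
\]
\end{lemma}

\begin{proof}
Condition \eqref{rel} holds, and $m$, $n$ are coprime. Let $Z$ be the set of $y\in Y$ such that $1<\per_a(y)\leqslant2|A|$ and $\per_a(y)$ is coprime to $mn$. By Proposition \ref{model}(c), Lemma \ref{finite}, and Proposition \ref{val} applied to each prime divisor of $mn$,
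\begin{equation}\label{good}
\mu(Y\setminus Z)=O(\log q/q).
\end{equation}

Put $f=w_t-w_a$, $M=q|A|$, and
\[
\bar f=\frac1M\sum_{i=0}^{M-1}f\circ a^i.
\]
Both $|f|$ and $|\bar f|$ are bounded by $2$. Lemma \ref{dist} and Proposition \ref{model}(a) give $|a^i|=O(\log q)$ uniformly for $0\leqslant i<M$. Hence, by \eqref{inv},
\begin{equation}\label{aver}
\mu(f)=\mu(\bar f)+O(\log q/q).
\end{equation}

Let $y\in Z$ and $P=\per_a(y)$. The sum defining $\bar f(y)$ consists of complete passages through the $\langle a\rangle$-orbit of $y$ and fewer than $P$ further terms. So $\bar f(y)$ differs from the average of $f$ over this orbit by at most $4P/M\leqslant8/q$. By Lemma \ref{orbit},
\[
\bar f(y)\geqslant\frac1{30\,(\log(2|A|))^2}-\frac8q\quad\mbox{for all $y\in Z$}.
\]
Together with \eqref{good} and \eqref{aver}, this gives
\[
\mu(f)\geqslant\frac1{30\,(\log(2|A|))^2}-O\Big(\frac{\log q}q\Big).
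\]
Since $\log(2|A|)=O(\log q)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main3}}]
If $a_{i+1}=e$, then $t_i=e$, so $a_i^{m_i}=a_i^{n_i}$ and $a_i=e$. Thus either all the $a_i$ are equal to $e$, or none is. Suppose that none is.

Write $t_i=h_ia_{i+1}h_i^{-1}$ with $h_i\in\Bir(X)$. Apply Proposition \ref{model} to the group $G$ generated by all $a_i$ and $h_i$, and to $E=\{a_i\mid i\in\mathbb Z/r\}$. By \eqref{conj} and \eqref{inv},
\[
\mu(w_{t_i})=\mu(w_{a_{i+1}})+O(1/q).
\]
Lemma \ref{gain} now shows that, for all sufficiently large $q\in Q$,
\[
\mu(w_{a_{i+1}})>\mu(w_{a_i})\quad\mbox{for every $i\in\mathbb Z/r$}.
\]
Summing over $i$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{hig}}]
Statement (a) and the ``only if'' part of (b) follow from Theorem \ref{main3} with $t_i=a_{i+1}$. Conversely, if $|m_i-n_i|\neq1$, then the group in (b) maps onto $\mathbb Z/(m_i-n_i)$, and hence onto $\mathbb Z/p$ for some prime $p$. The latter acts faithfully on $\mathbb A^p$ by permuting the coordinates.

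For (c), apply Theorem \ref{main3} with $r=1$ to the images of $a$ and $bab^{-1}$. The image of $a$ is trivial, so the image of the group is generated by that of $b$.
\end{proof}

\section{Final remarks}

(a) The lower bound on $v_p(N)$ in Theorem \ref{centr} cannot be weakened. Let ${\rm char}(k)=0$, let $v_p(m)\neq v_p(n)$, and let $p$ divide $\delta$. In the subgroup $\Gamma\subset\Cr_2$ constructed in Section \ref{p2}, the element $tat^{-1}$ commutes with $a^\delta$. It does not commute with $a^{\delta/p}$, as one sees in the quotient $(\mathbb Z/\delta)*\mathbb Z$.

\vskip 1mm

(b) Algebraic geometry enters the proofs of Theorems \ref{centr} and \ref{main3} only through Proposition \ref{model}. These theorems therefore hold in any group whose finitely generated subgroups satisfy the conclusion of that proposition for some $d$. A bound on $|A_q|$ is essential for Lemma \ref{finite}: the amenable group $\BS(1,2)$, acting on itself, has almost invariant finite sets, although all $\langle a\rangle$-orbits are infinite.

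\vskip 1mm

(c) In positive characteristic, the answer to (Q3) and all the nonembeddability statements above remain valid. Our arguments do not decide whether the solvable groups $\BS(1,n)$ with $|n|\geqslant2$ embed into $\Bir(X)$ in this case.

\end{document}
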